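\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}

\title{Loss of regularity in first-order mean field games with many populations, and a counterexample to Brenier's conjecture on the pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We consider the first-order mean field planning problem with a local, strictly increasing coupling, when each agent has a destination of its own. For a single population on the circle, the density is known to be smooth and to approach equilibrium exponentially fast. We show that individual destinations destroy both properties. Whatever the coupling, the density need not be $C^1$ in dimension one, and it obeys no modulus of continuity in dimension two. For critical power couplings it can be discontinuous at almost every point. The long time behavior is algebraic, and its profile is the pressure of Brenier's least action problem for incompressible fluids. We disprove Brenier's conjecture that this pressure is semiconcave. The conjecture fails in every dimension, even when the datum is a measure-preserving map, and in dimension at least two there are data whose pressure is discontinuous almost everywhere. The examples are built from invariant measures of Hamiltonian flows. The main observation is that their optimality follows from a one-sided curvature bound which does not imply continuity.
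\end{abstract}
\noindent\textit{\small MSC: 35Q89, 35B65, 49Q20, 35Q31.}\\
\textit{\small Keywords: multi-population mean field games; planning problem; generalized incompressible flows; regularity of the pressure; Maupertuis principle; turnpike property.}

\tableofcontents

\section{Introduction}
This paper determines how irregular a first-order mean field game (MFG) with local coupling can be when the agents do not share a common goal. For $K$ populations competing for space on the torus, the planning problem reads
\begin{equation}\tag{MFGP$_K$}\label{MFGPK}
\begin{cases}
-u^k_t+H(Du^k)=f(m),\quad m=m^1+\dots+m^K & \text{in } Q_T=\T^d\times(0,T),\\
m^k_t-\dv(m^kDH(Du^k))=0 & \text{in } Q_T,\\
m^k(\cdot,0)=m^k_0,\quad m^k(\cdot,T)=m^k_T & \text{in } \T^d,
\end{cases}
\end{equation}
where $H(\xi)=|\xi|^\gamma/\gamma$ and $f$ is strictly increasing. We allow every origin--destination pair to be a population. The datum is then a \emph{plan} $\pi$, that is, a probability measure on $\T^d\times\T^d$, and the equilibrium is a probability measure $\eta$ on paths which solves
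\begin{equation}\tag{P}\label{P}
\min\Big\{\A(\eta)+\iint_{Q_T}F(m_\eta)\ :\ (\omega(0),\omega(T))_\#\eta=\pi\Big\},\qquad \A(\eta)=\int\!\!\int_0^TL(\dot\omega)\,dt\,d\eta(\omega).
\end{equation}
Here $L=H^*$, $F'=f$, and $m_\eta$ is the total density, which is uniquely determined by $\pi$. When congestion becomes a hard constraint and $\gamma=2$, one obtains Brenier's least action problem for an incompressible fluid \cite{B89},
\begin{equation}\tag{B}\label{B}
\min\big\{\A(\eta)\ :\ (\omega(0),\omega(T))_\#\eta=\pi,\ m_\eta\equiv1\big\}.
\end{equation}
The role of $f(m)$ is then played by $-p$, where $p$ is the pressure.

The theory of MFG goes back to Lasry and Lions \cite{LL} and to Huang, Malham\'e and Caines \cite{HMC}. For one population, Lions \cite{Lions} observed that \eqref{MFGPK} reduces to a scalar elliptic equation, and this has led to a rich regularity theory \cite{Munoz,Porretta}. In dimension one, Mimikos-Stamatopoulos and Mu\~noz \cite{MM} proved, for a general class of Hamiltonians, that smooth positive data give smooth solutions, that rough data are regularized instantly when a negative power of them is integrable, and that the density approaches its equilibrium value exponentially fast. For compactly supported data the density is still continuous \cite{CMP}, and its sharp regularity was found in \cite{Munoz26}.

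Our first result shows that this regularity is a feature of homogeneous populations. Assumptions (H), (F) and (Q) are listed in Section \ref{SecAss}. We say that a function in $L^\infty$ is \emph{almost everywhere discontinuous} if each of its representatives is discontinuous at almost every point.

\begin{thm}\label{ThmMFG}
Assume (H) and (F). In each of the following cases there is a plan $\pi$ for which \eqref{P} has a solution, and its density $m$ is independent of time, is bounded above and below by positive constants, and has the stated property.
\begin{enumerate}[label=(\roman*)]
\item Let $d\geq2$, $1<\gamma<d$ and $f(m)=m^{\gamma/(d-\gamma)}$, and let $T$ be small. Then $m$ is almost everywhere discontinuous.
\item Let $d\geq2$ and $\gamma=2$, let $f$ and $T$ be arbitrary, and let $\varpi$ be any modulus of continuity. Then $m$ is continuous, and $|m(x)-m(0)|/\varpi(|x|)$ is unbounded as $x\to0$.
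\item Let $d=1$ and $\gamma=2$, let $f$ and $T$ be arbitrary, let $\phi$ satisfy (Q), and let $\epsilon>0$ be small. Then $f(m)=c+\epsilon\phi$ for some constant $c$. In particular, $f(m)$ may fail to be $C^1$, and it may be $C^1$ and fail to be semiconvex.
\end{enumerate}
\end{thm}

Every example persists in higher dimensions. Thus, for the quadratic Hamiltonian, (i) covers $f(m)=m^2$ when $d\geq3$ and $f(m)=m$ when $d\geq4$. When $d=2$, it covers every $f(m)=m^\theta$ with $\theta>1$, for a suitable $\gamma$.

We next describe the long time behavior. If the marginals of $\pi$ are uniform, a single population would stay at rest, with $m\equiv1$. With individual destinations the deviation from $1$ has order $T^{-2}$, and it is governed by \eqref{B}.

\begin{thm}\label{ThmLong}
Let $d\geq1$, $\gamma=2$ and $f(m)=m^\theta$ with $\theta>0$, and let $\pi$ have uniform marginals. Let $m^T$ be the density of the solution to \eqref{P} with horizon $T$, and let $p$ be the pressure of \eqref{B} with horizon $1$, normalized to have zero spatial mean. Then, as $T\to\infty$,
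\[\theta T^2\big(m^T(x,Ts)-1\big)\to-p(x,s)\quad\text{in the sense of distributions on }\T^d\times(0,1).\]
\end{thm}

The regularity of $p$ is an old question. Brenier \cite{B93,B99} proved that $Dp$ is unique and is locally a measure, and Ambrosio and Figalli \cite{AF08} improved this to $p\in L^2_{\rm loc}((0,T);BV(\T^d))$. In \cite{B13}, Brenier exhibited a pressure which is semiconcave and no better, and he conjectured that the pressure is always semiconcave in $x$, locally in $(0,T)$. Our main result disproves this conjecture, and shows that even continuity fails.

\begin{thm}\label{ThmBrenier}
Let $T>0$.
\begin{enumerate}[label=(\roman*)]
\item If $d\geq2$, there is a plan with uniform marginals for which the pressure of \eqref{B} is bounded, independent of time, and almost everywhere discontinuous.
\item If $d\geq1$, there is an invertible measure-preserving map $h$ of $\T^d$ with the following property. If $p$ is the pressure for $\pi=(\mathrm{id},h)_\#dx$, then $\int\chi(t)p(\cdot,t)\,dt$ is not semiconcave for any nonzero $0\leq\chi\in C_c^\infty(0,T)$.
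\end{enumerate}
\end{thm}

The idea is clearest for \eqref{B} in dimension two. Given $s:\T^2\to\R$, let $p=-e^{2s}$, and release from each point, uniformly in all directions, particles of zero energy for the equation $\ddot\omega=-Dp(\omega)$. By Liouville's theorem the resulting flow is incompressible, for every $s$. By the Maupertuis principle the particles follow geodesics of the metric $e^{2s}|dx|^2$, and they minimize the action as long as these geodesics minimize length. The curvature of the metric is $-e^{-2s}\Delta s$. Hence the flow is optimal during a time which depends only on $\|s\|_\infty$ and on a \emph{lower} bound for $\Delta s$. But bounded subharmonic functions can be almost everywhere discontinuous. In higher dimensions the same Liouville measure has a nonconstant density, which matches the critical coupling of Theorem \ref{ThmMFG}(i).

Some questions remain open. We do not know whether the density and the pressure are always locally bounded, or whether they are continuous when $d=1$. The plan in Theorem \ref{ThmBrenier}(i) is not induced by a map, and the map in (ii) is not smooth. Our examples use a continuum of populations. For \eqref{MFGPK} they only rule out estimates that are uniform in $K$ (Remark \ref{RmkFinite}), and they say nothing about $K=1$.

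The assumptions and definitions are collected in Section \ref{SecAss}, and the optimality criteria in Section \ref{SecPrices}. Section \ref{SecConformal} constructs the discontinuous examples. Section \ref{SecGeneral} treats arbitrary couplings and completes the proof of Theorem \ref{ThmMFG}. Theorem \ref{ThmBrenier} is completed in Section \ref{SecMap}, and Theorem \ref{ThmLong} is proved in Section \ref{SecLong}.

Several ingredients are classical. Invariant measures were used to solve \eqref{B}, for quadratic pressures, by Brenier \cite{B89} and by Bernot, Figalli and Santambrogio \cite{BFS}. Pathwise optimality conditions for rough pressures are studied in \cite{AF09}. The stationary distributions of Section \ref{SecGeneral} come from Abel inversion, as for the Bernstein--Greene--Kruskal waves of plasma physics \cite{BGK}, whose constant density version appears in \cite{HH}. Lemma \ref{LemInj} is Klingenberg's lifting argument. Theorem \ref{ThmLong} is proved by a standard penalization argument, and related approximations of \eqref{B} are found in \cite{B99,MeMi}. For the weak theory of local first-order MFG, which owes much to \cite{B99}, we refer to \cite{CGPT,CMS}, and for Sobolev and $L^\infty$ estimates to \cite{Sant,GM,LS}.

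\subsection*{Notation}
We write $\T^d=\R^d/\mathbb Z^d$, $\T=\T^1$, and $|x|$ for the distance to the origin. Functions on $\T^d$ are identified with periodic functions, and $B_r$ is the ball of radius $r$ centered at $0$. The symbol $D$ denotes spatial derivatives, and $\rho_n$ is a sequence of even mollifiers. A function is semiconcave if its distributional Hessian is bounded above, and semiconvex if it is bounded below. Constants denoted by $C$ may change from line to line.

\section{Assumptions and definitions}\label{SecAss}
\begin{itemize}
\item[(H)] (The Hamiltonian) $H(\xi)=|\xi|^\gamma/\gamma$ with $\gamma>1$, so that $L(v)=|v|^{\gamma'}/\gamma'$, where $1/\gamma+1/\gamma'=1$.
\item[(F)] (The coupling) $f:(0,\infty)\to\R$ is continuous and strictly increasing, and $F$ is a primitive of $f$, extended by its limit at $0$.
\item[(Q)] (One-dimensional profiles) The function $\phi:\T\to\R$ satisfies, in the sense of distributions and for some $K_0\geq0$, one of the following:
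\begin{gather}
\phi''\geq-K_0;\tag{Q1}\label{Q1}\\
\phi\in C^1(\T),\quad \phi''\geq-K_0|x-x_0|^{-\beta},\quad\text{where } 0<\beta<\tfrac12\text{ and }\phi'(x_0)\neq0.\tag{Q2}\label{Q2}
\end{gather}
\item[(S)] (Conformal factors, $d\geq2$) The function $s\in L^1(\T^d)$ satisfies, in the sense of distributions and for some $K_0>0$,
\begin{equation}\tag{S1}\label{S}
\partial_{ee}s+\partial_{e'e'}s\geq-K_0\quad\text{for every orthonormal pair } e,e'.
\end{equation}
\end{itemize}
When $d=2$, \eqref{S} says that $\Delta s\geq-K_0$. In general it is a weakened form of $2$-plurisubharmonicity \cite{HL}.

A \emph{flow} is a probability measure $\eta$ on $C([0,T];\T^d)$ such that $\A(\eta)<\infty$ and the image of $\eta\otimes dt$ under $(\omega,t)\mapsto(\omega(t),t)$ has a density $m_\eta$ on $Q_T$. Its \emph{plan} is $\pi_\eta=(\omega(0),\omega(T))_\#\eta$, and it is \emph{incompressible} if $m_\eta\equiv1$. Both \eqref{P} and \eqref{B} are posed over flows. Since $F$ is strictly convex, all solutions to \eqref{P} have the same density. We recall that $\A$ is lower semicontinuous and has compact sublevel sets for the weak convergence of measures.

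When $\gamma=2$, we associate to a flow the vector distribution
\[\langle\G_\eta,\zeta\rangle=\int\!\!\int_0^T\dot\omega(t)\cdot\frac{d}{dt}\zeta(\omega(t),t)\,dt\,d\eta(\omega),\qquad\zeta\in C_c^\infty(Q_T;\R^d).\]
The pressure is defined by the following result of Brenier \cite{B89,B93} (see also \cite{AF09}).

\begin{thm}\label{ThmKnown}
Let $\gamma=2$ and let $\pi$ have uniform marginals. Then \eqref{B} has a solution. There is a distribution $p$ on $Q_T$, unique up to a distribution of $t$ alone, such that $\G_\eta=Dp$ for every solution $\eta$.
\end{thm}

\begin{defn}
A function $q\in L^\infty(\T^d)$ is a \emph{price} for the flow $\eta$ if
\[\A(\eta)+\iint_{Q_T}q\,m_\eta\leq\A(\eta')+\iint_{Q_T}q\,m_{\eta'}\quad\text{for every flow }\eta'\text{ with }\pi_{\eta'}=\pi_\eta.\]
If $q$ is continuous, a path is \emph{$q$-minimizing} if it minimizes $\int_0^T(L(\dot\omega)+q(\omega))\,dt$ among all paths in $\T^d$ with the same endpoints.
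\end{defn}

A flow concentrated on $q$-minimizing paths has price $q$. A flow on $\T^k$ with price $q$ extends to $\T^d$, $d>k$, by letting the other coordinates be uniformly distributed and at rest. The extension still has price $q$, because projecting a competitor onto $\T^k$ does not increase $\A$. It is therefore enough to construct each example in the lowest dimension.

\section{Prices and minimizing paths}\label{SecPrices}
We first check that a price certifies optimality.

\begin{lem}\label{LemPrice}
Let $q$ be a price for $\eta$.
\begin{enumerate}[label=(\roman*)]
\item If $q=f(m_\eta)$, then $\eta$ solves \eqref{P} for the plan $\pi_\eta$.
\item If $\gamma=2$ and $\eta$ is incompressible, then $\eta$ solves \eqref{B} for the plan $\pi_\eta$, and $\G_\eta=-Dq$. That is, the pressure is $-q$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from $F(m_{\eta'})\geq F(m_\eta)+q(m_{\eta'}-m_\eta)$. In (ii), optimality is clear. Given $\zeta\in C_c^\infty(Q_T;\R^d)$, let $\eta_\epsilon$ be the image of $\eta$ under
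\begin{equation}\label{Inner}
\omega\mapsto\omega+\epsilon\zeta(\omega(\cdot),\cdot).
\end{equation}
The plan is unchanged, $\A(\eta_\epsilon)=\A(\eta)+\epsilon\langle\G_\eta,\zeta\rangle+O(\epsilon^2)$, and $m_{\eta_\epsilon}=1-\epsilon\dv\zeta+O(\epsilon^2)$ uniformly. Since $\epsilon$ may have either sign, $\langle\G_\eta,\zeta\rangle=\iint q\dv\zeta$.
\end{proof}

\begin{lem}\label{LemG}
Let $\gamma=2$. If $\eta_n\to\eta$ weakly and $\A(\eta_n)\to\A(\eta)<\infty$, then $\G_{\eta_n}\to\G_\eta$ in the sense of distributions.
\end{lem}
\begin{proof}
By Skorokhod's theorem there are random paths $\omega_n$ and $\omega$, with laws $\eta_n$ and $\eta$, such that $\omega_n\to\omega$ uniformly almost surely. Then $\dot\omega_n\to\dot\omega$ weakly in $L^2(\mathbb P\otimes dt)$. The norms converge, so the convergence is strong, and we may pass to the limit in the definition of $\G_{\eta_n}$.
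\end{proof}

The next lemma lets us pass from smooth prices to rough ones.

\begin{lem}\label{LemLimit}
Let $q_n$ be continuous. Let $\eta_n$ be flows with time-independent densities $m_n$, concentrated on $q_n$-minimizing paths of speed at most $V$. Assume that $q_n$ and $m_n$ are uniformly bounded and converge almost everywhere to $q$ and $m$. Then a subsequence of $\eta_n$ converges to a flow with density $m$ and price $q$.
\end{lem}
\begin{proof}
By the Arzel\`a--Ascoli and Prokhorov theorems, a subsequence converges to a flow $\eta$, whose density is $m$. Let $c_n(x,y)$ be the minimum of $\int_0^T(L(\dot\omega)+q_n(\omega))\,dt$ over paths from $x$ to $y$. These functions are uniformly bounded. They are also uniformly Lipschitz. Indeed, if $\delta=|x-x'|\leq T/2$, we may go from $x'$ to $x$ at unit speed, and then run through a minimizer from $x$ to $y$ in time $T-\delta$. This gives $c_n(x',y)\leq c_n(x,y)+C\delta$, and the second variable is treated in the same way.

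Since $\pi_{\eta_n}\to\pi_\eta$, every flow $\eta'$ with plan $\pi_\eta$ satisfies
\[\A(\eta')+\iint q_nm_{\eta'}\geq\int c_n\,d\pi_\eta=\int c_n\,d\pi_{\eta_n}+o(1)=\A(\eta_n)+\iint q_nm_n+o(1).\]
We conclude by dominated convergence and the lower semicontinuity of $\A$.
\end{proof}

We close with a criterion which asks for semiconvexity only on average along the path.

\begin{lem}\label{LemSecond}
Let $\gamma=2$ and $\phi\in C(\T^d)$. Let $\omega$ be a path near which $\phi$ is smooth, with $\ddot\omega=D\phi(\omega)$ and $|\dot\omega|\leq V$. Assume that, for almost every $t$ and all $z\in\R^d$,
\[\phi(\omega(t)+z)\geq\phi(\omega(t))+D\phi(\omega(t))\cdot z-k(t)|z|^2,\qquad\text{where } k\geq0\text{ and }\int_0^Tk\leq k_0.\]
If $T$ is small, depending only on $k_0$, $V$ and $\osc\phi$, then $\omega$ is $\phi$-minimizing.
\end{lem}
\begin{proof}
Lift $\omega$ and a competitor to $\R^d$ with the same starting point, and write the competitor as $\omega+z$. If $z(T)=0$, an integration by parts shows that the excess cost is at least
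\[\frac12\int_0^T|\dot z|^2-k_0\|z\|_\infty^2\geq\Big(\frac12-k_0T\Big)\int_0^T|\dot z|^2\geq0.\]
Otherwise $|z(T)|\geq1$, and the competitor travels at least $1-VT\geq\frac12$. Its kinetic action is then at least $1/(8T)$, which exceeds $T(V^2/2+\osc\phi)$ for small $T$.
\end{proof}

\section{Conformal metrics and discontinuous equilibria}\label{SecConformal}
Throughout this section $d\geq2$. We begin with a lower bound on the injectivity radius that requires no modulus of continuity for the metric.

\begin{lem}\label{LemInj}
Let $n$ be a smooth function on $\T^d$ such that $\Lambda^{-1}\leq n\leq\Lambda$ and $\log n$ satisfies \eqref{S}. There is $\ell_0=\ell_0(K_0,\Lambda)>0$ such that every geodesic of $g=n^2|dx|^2$ of length at most $\ell_0$ minimizes length between its endpoints.
\end{lem}
\begin{proof}
Let $s=\log n$. The sectional curvature of the plane spanned by a Euclidean orthonormal pair $e,e'$ is
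\[-n^{-2}\big(\partial_{ee}s+\partial_{e'e'}s+|Ds|^2-(\partial_es)^2-(\partial_{e'}s)^2\big)\leq K_0\Lambda^2=:\kappa^2.\]
By Rauch's comparison theorem \cite[Ch.~10]{doCarmo}, for each $x$ the map $\exp_x$ is a local diffeomorphism on the ball $\mathcal B$ of radius $\pi/\kappa$ in the tangent space. Every curve issued from $x$ of $g$-length less than $\pi/\kappa$ has a unique lift to $\mathcal B$ starting at $0$. Indeed, by the Gauss lemma the norm of a partial lift is at most the length of the curve, so the lift stays in a compact subset of $\mathcal B$ and can be continued.

Choose $\ell_0$ with $\Lambda\ell_0<\frac12$ and $\Lambda^2\ell_0<\pi/\kappa$. Let $\omega_0:[0,1]\to\T^d$ be a geodesic from $x$ to $y$ of length at most $\ell_0$, and let $\omega_1$ be a minimizing one. Both have Euclidean length less than $\frac12$, so they lift to paths in $\R^d$ with common endpoints. The curves $(1-\lambda)\omega_0+\lambda\omega_1$, $0\leq\lambda\leq1$, have $g$-length at most $\Lambda^2\ell_0$, so they lift to $\mathcal B$. The endpoint of the lift depends continuously on $\lambda$ and lies in the discrete set $\mathcal B\cap\exp_x^{-1}(y)$. It is therefore constant. For $\lambda=0$ and $\lambda=1$ it equals $\dot\omega_0(0)$ and $\dot\omega_1(0)$, and so $\omega_0=\omega_1$.
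\end{proof}

\begin{prop}\label{PropConformal}
Let $s\in L^\infty(\T^d)$ satisfy \eqref{S}. There is $T_0=T_0(K_0,\|s\|_\infty,\gamma)>0$ such that, for every $T\leq T_0$, there is a flow with
\[\text{density}\quad m=\frac{e^{(d-\gamma)s}}{\int_{\T^d}e^{(d-\gamma)s}}\qquad\text{and price}\quad q=e^{\gamma s}.\]
\end{prop}
\begin{proof}
Assume first that $s$ is smooth. Set $n=\gamma^{1/\gamma}e^s$, so that $q=n^\gamma/\gamma$, and fix $\Lambda$ with $\Lambda^{-1}\leq n\leq\Lambda$. On $\T^d\times\mathbb S^{d-1}$ consider the system
\begin{equation}\label{Ray}
\dot x=n^{\gamma-1}\vartheta,\qquad\dot\vartheta=n^{\gamma-2}\big(Dn-(Dn\cdot\vartheta)\vartheta\big).
\end{equation}
In terms of Euclidean arclength $\sigma$ it reads $dx/d\sigma=\vartheta$ and $d(n\vartheta)/d\sigma=Dn$. Its trajectories are thus reparametrized geodesics of $g=n^2|dx|^2$. The measure $n^{d-\gamma}dx\,d\vartheta$ is invariant, because
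\[\dv_x(n^{d-1}\vartheta)+n^{d-2}\dv_\vartheta\big(Dn-(Dn\cdot\vartheta)\vartheta\big)=(d-1)n^{d-2}Dn\cdot\vartheta-(d-1)n^{d-2}Dn\cdot\vartheta=0.\]
Let $\eta$ be the law of $x(\cdot)$ when the initial condition is distributed according to this measure, normalized. Then $m_\eta=m$, and the speeds are at most $\Lambda^{\gamma-1}$.

By Young's inequality,
\begin{equation}\label{Young}
L(v)+q(x)\geq n(x)|v|,\quad\text{with equality when }|v|=n(x)^{\gamma-1}.
\end{equation}
Hence the cost of any path is at least its $g$-length, with equality for the trajectories of \eqref{Ray}. These have $g$-length at most $\Lambda^\gamma T$. By Lemma \ref{LemInj}, they are $q$-minimizing if $T\leq T_0:=\ell_0\Lambda^{-\gamma}$.

For general $s$, the functions $s*\rho_j$ satisfy \eqref{S} with the same constant, are bounded by $\|s\|_\infty$, and converge to $s$ almost everywhere. Lemma \ref{LemLimit} completes the proof.
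\end{proof}

It remains to choose $s$. We use the classical device of placing logarithmic poles on a dense set.

\begin{lem}\label{LemBad}
There is a function $\bar s$ satisfying \eqref{S} such that $0<\bar s\leq1$ almost everywhere and the essential infimum of $\bar s$ on every ball is $0$. In particular, $\bar s$ is almost everywhere discontinuous.
\end{lem}
\begin{proof}
For $\delta>0$ and an orthonormal pair $e,e'$,
\[(\partial_{ee}+\partial_{e'e'})\tfrac12\log(|x|^2+\delta)=\frac{2\big(|x|^2+\delta-(x\cdot e)^2-(x\cdot e')^2\big)}{(|x|^2+\delta)^2}\geq0.\]
Let $0\leq\chi\leq1$ be smooth, supported in $B_{1/2}$ and equal to $1$ near $0$. It follows that $\Gamma=\chi\log|x|$ is a nonpositive function in $L^1(\T^d)$ which satisfies \eqref{S} for some $K_0$. Given a dense sequence $(x_k)$, set
\[U=\sum_{k\geq1}2^{-k}\Gamma(\cdot-x_k),\qquad\bar s=e^U.\]
Then $U\leq0$ is integrable and satisfies \eqref{S}, so $0<\bar s\leq1$ almost everywhere. For $U_j=U*\rho_j\leq0$ we have
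\[(\partial_{ee}+\partial_{e'e'})e^{U_j}\geq e^{U_j}(\partial_{ee}+\partial_{e'e'})U_j\geq-K_0,\]
and $e^{U_j}\to\bar s$ in $L^1$. Thus $\bar s$ satisfies \eqref{S}. Near $x_k$ we have $\bar s(x)\leq|x-x_k|^{2^{-k}}$, so the essential infimum on every ball is $0$. Consequently, any representative of $\bar s$ is discontinuous at every point where it is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMFG}(i)]
Apply Proposition \ref{PropConformal} to $s=c+\bar s$, where the constant $c$ is such that $\int e^{(d-\gamma)s}=1$. Then $q=m^{\gamma/(d-\gamma)}=f(m)$. By Lemma \ref{LemPrice}(i), the flow solves \eqref{P}. Its density $e^{(d-\gamma)s}$ is almost everywhere discontinuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBrenier}(i)]
It suffices to treat $d=2$. For $\gamma=2$ and $s=\bar s$, Proposition \ref{PropConformal} gives an incompressible flow on $[0,T_0]$ with price $e^{2\bar s}$. After a linear change of time we obtain an incompressible flow on $[0,T]$ with price $(T_0/T)^2e^{2\bar s}$. By Lemma \ref{LemPrice}(ii), it solves \eqref{B}, and its pressure is $-(T_0/T)^2e^{2\bar s}$.
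\end{proof}

\begin{rmk}\label{RmkFinite}
Let $\eta$, $\pi$ and $m$ be as in Theorem \ref{ThmMFG}(i), and let $\theta=\gamma/(d-\gamma)$. Divide $\T^d$ into cubes of side $1/j$, and group the agents according to the cubes which contain their origin and their destination. This defines data for \eqref{MFGPK} with $K=j^{2d}$. Its variational solution minimizes the functional in \eqref{P} when only the initial and terminal densities of each group are prescribed. The flow $\eta$ is a competitor, and the plans of the minimizers converge to $\pi$. By lower semicontinuity and the uniqueness of $m$, the total densities converge to $m$ weakly in $L^{1+\theta}(Q_T)$, with convergence of the norms, and hence strongly. So they have no common modulus of continuity on any open subset of $Q_T$, although the total initial and terminal densities are bounded above and below independently of $K$.
\end{rmk}

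\section{Arbitrary couplings}\label{SecGeneral}
In this section $\gamma=2$. To handle a general $f$, we superpose invariant measures on different energy levels.

\begin{defn}
A function $\phi\in C(\T^d)$ is \emph{realizable} if there is $T_0>0$ with the following property. For every $T\leq T_0$ and every continuous nondecreasing $M:[\min\phi,\max\phi]\to[\frac9{10},\frac{11}{10}]$ with $\int M(\phi)=1$, there is a flow with density $M(\phi)$ and price $\phi$.
\end{defn}

\begin{lem}\label{LemScale}
Let $\phi$ be realizable, and let $T>0$. For every small $\epsilon>0$ there are a constant $c$ and a solution to \eqref{P} whose density satisfies $\frac9{10}\leq m\leq\frac{11}{10}$ and $f(m)=c+\epsilon\phi$.
\end{lem}
\begin{proof}
By the intermediate value theorem, there is $c\in[f(1)-\epsilon\max\phi,\,f(1)-\epsilon\min\phi]$ such that $M(y)=f^{-1}(c+\epsilon y)$ satisfies $\int M(\phi)=1$. For small $\epsilon$, the function $M$ takes values in $[\frac9{10},\frac{11}{10}]$, and $\sqrt\epsilon\,T\leq T_0$. Take the corresponding flow on $[0,\sqrt\epsilon\,T]$, and replace each path $\omega$ by $\omega(\sqrt\epsilon\,\cdot)$. The new flow has price $c+\epsilon\phi$, and Lemma \ref{LemPrice}(i) applies.
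\end{proof}

\subsection{The one-dimensional case}
\begin{prop}\label{PropOneD}
Every function $\phi$ satisfying (Q) is realizable.
\end{prop}
\begin{proof}
Let $\phi_j=\phi*\rho_j$ and $a_j=\min\phi_j$. For $c\geq a_j$, define
\[g_c(x,v)=\frac1\pi\big(2(\phi_j(x)-c)-v^2\big)^{-1/2}\]
where the quantity in parentheses is positive, and $g_c=0$ elsewhere. This is a function of the energy $v^2/2-\phi_j(x)$, so $g_c\,dx\,dv$ is invariant under $\ddot x=\phi_j'(x)$. Moreover, $\int g_c\,dv=\one_{\{\phi_j>c\}}$. Hence
\[\mu_j=M(a_j)\Big(g_{a_j}\,dx\,dv+\one_{\{\phi_j=a_j\}}\,dx\,\delta_0(dv)\Big)+\Big(\int_{a_j}^{\max\phi_j}g_c\,dM(c)\Big)dx\,dv\]
is invariant and has spatial density $M(\phi_j)$. Its speeds are at most $V=\sqrt{2\osc\phi}$. Let $\eta_j$ be the law of the trajectory issued from $\mu_j$, normalized. By Lemma \ref{LemLimit}, we only need to verify the hypothesis of Lemma \ref{LemSecond} with a constant $k_0$ independent of $j$. Under \eqref{Q1} this is immediate.

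Assume \eqref{Q2}. The average of $|\cdot-x_0|^{-\beta}$ over any interval containing $x$ is at most $C|x-x_0|^{-\beta}$. We use this fact twice, first for the mollification and then in Taylor's formula, and obtain
\[\phi_j(x+z)\geq\phi_j(x)+\phi_j'(x)z-C|x-x_0|^{-\beta}z^2\qquad\text{for all }z\in\R.\]
Choose $\delta,b>0$ such that $|\phi_j'|\geq b$ on $\{|x-x_0|\leq2\delta\}$ for all large $j$, and let $T\leq1$ satisfy $VT\leq\delta$. A trajectory either stays at distance at least $\delta$ from $x_0$, or stays within $2\delta$ of it. In the second case $\ddot\omega$ has a fixed sign and $|\ddot\omega|\geq b$, so
\[|\{t:|\omega(t)-x_0|\leq y\}|\leq C\sqrt y\qquad\text{for all }y>0.\]
Since $\beta<\frac12$, in both cases $\int_0^T|\omega(t)-x_0|^{-\beta}dt\leq C$, uniformly in $j$.
\end{proof}

An example to be used later is
\begin{equation}\label{PhiStar}
\phi_*(x)=1-\cos2\pi x-\delta\chi(x)\,|x-\tfrac14|^{5/3},
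\end{equation}
where $\chi$ is a smooth cutoff supported in $(\frac18,\frac38)$ and equal to $1$ near $\frac14$, and $\delta>0$ is small. It satisfies \eqref{Q2} with $\beta=\frac13$ and $x_0=\frac14$, and $\phi_*''(x)\to-\infty$ as $x\to\frac14$.

\subsection{Radial profiles in the plane}
Let $r=|x|$, $r_0=\frac1{64}$ and $r_1=\frac18$. Let $Q:(0,2r_0]\to(0,1)$ be smooth, with $Q'>0$ and $Q(0^+)=0$, and such that $\log Q$ is a convex function of $\log r$. Such a function can tend to $0$ as slowly as we wish. Indeed, every function that tends to $+\infty$ at $+\infty$ eventually dominates a smooth, concave, increasing and unbounded function. Extend $Q$ to a radial function $\phi\leq1$ on $\T^2$, continuous and smooth away from $0$, with
\[\phi'>0\ \text{ on }(0,r_1),\qquad\phi'\leq0\ \text{ for }r\geq r_1,\qquad\phi=-3\ \text{ for }r\geq\tfrac14.\]

\begin{prop}\label{PropRadial}
The function $\phi$ is realizable.
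\end{prop}
\begin{proof}
\textbf{Step 1: invariant measures.} The equation $\ddot x=D\phi(x)$ conserves the energy and, in $B_{1/4}$, the angular momentum $J=x\wedge\dot x$. For $c>-3$ and a weight $w\geq0$, let $\mu_{c,w}$ be the measure
\[\frac1{2\pi}\,w(|J|)\,\one_{\{\phi>c\}}\,dx\,d\vartheta,\qquad\dot x=\sqrt{2(\phi-c)}\,\vartheta,\quad\vartheta\in\mathbb S^1.\]
Almost every orbit has $J\neq0$, and so avoids both the origin and $\{\phi=c\}$. The computation following \eqref{Ray} then shows that $\mu_{c,w}$ is invariant. Where $\phi>c$, its spatial density is
\begin{equation}\label{Abel}
\frac2\pi\int_0^{R_c(r)}\frac{w(J)\,dJ}{\sqrt{R_c(r)^2-J^2}},\qquad R_c(r)=r\sqrt{2(\phi(r)-c)_+}.
\end{equation}
For $\ell\geq0$ and $w_\ell(J)=J(J^2-\ell^2)^{-1/2}\one_{\{J>\ell\}}$, this density equals $\one_{\{R_c>\ell\}}$.

\textbf{Step 2: the core.} For $i=1,2$, let $R_i=R_{-i}$, which is increasing on $[0,r_1]$, and let $\ell_i=R_i(r_0)\leq\sqrt6\,r_0$. Let $\nu_i$ be the positive measure on $[0,\ell_i]$ defined by
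\[\nu_i([0,R_i(r)])=\tfrac12M(\phi(r)),\qquad0\leq r\leq r_0.\]
Its mass is at most $\frac{11}{20}$. Set $W_i(J)=\one_{\{J<\ell_i\}}\int w_\ell(J)\,d\nu_i(\ell)$, and let $D_i$ be the spatial density of $\mu_{-i,W_i}$. By Step 1,
\[D_i=\tfrac12M(\phi)\ \text{ for }0<r\leq r_0,\qquad D_i\leq\tfrac{11}{20}\ \text{ everywhere}.\]
Where $R_i\geq\ell_i$, \eqref{Abel} shows that $D_i$ is a continuous nonincreasing function of $R_i$. Since $\int_0^{\ell_i}W_i\leq\ell_i$, it also shows that $D_i\leq\frac14$ where $R_i\geq3\ell_i$.

\textbf{Step 3: the remaining density.} On $[r_0,r_1]$, the function $M(\phi)-D_1-D_2$ is continuous and nondecreasing, and it vanishes at $r_0$. It therefore equals $\Psi(\phi)$, for a continuous nondecreasing $\Psi$ which vanishes on $(-\infty,\phi(r_0)]$. The invariant measure $\int\mu_{c,1}\,d\Psi(c)$ has spatial density $\Psi(\phi)$, and it lives in $\{r>r_0\}$. The remainder
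\[E=M(\phi)-D_1-D_2-\Psi(\phi)\]
vanishes for $0<r\leq r_1$. We claim that $E\geq0$ for $r>r_1$.

If $\phi(r)\geq\phi(r_0)$, choose $r'\in[r_0,r_1]$ with $\phi(r')=\phi(r)$. Then $R_i(r)\geq R_i(r')\geq\ell_i$, so $D_i(r)\leq D_i(r')$ and $E(r)\geq E(r')=0$.

If $\phi(r)<\phi(r_0)$, then $\Psi(\phi(r))=0$. When $\phi(r)<-\frac32$ we have $D_1(r)=0$. When $\phi(r)\geq-\frac32$ we have $R_2(r)\geq r_1\geq3\ell_2$, and so $D_2(r)\leq\frac14$. In both cases $D_1+D_2\leq\frac{11}{20}+\frac14<\frac9{10}$, which proves the claim.

Since $\phi'\leq0$ for $r\geq r_1$, the density $E$ can be carried by circular orbits of speed $\sqrt{-r\phi'(r)}$, and by particles at rest for $r\geq\frac14$. Adding all the pieces, we obtain an invariant probability measure with spatial density $M(\phi)$. Its speeds are bounded by a constant $V$ independent of $M$.

\textbf{Step 4: minimality.} Let $VT\leq r_0/2$. If a trajectory $\omega$ stays in $\{r\geq r_0/2\}$, Lemma \ref{LemSecond} applies with a constant function $k$, because $\phi$ is bounded and is smooth away from $0$.

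Otherwise $\omega$ stays in $B_{r_0}$. It then comes from one of the measures of Step 2, and it avoids the origin. A competitor which leaves $B_{2r_0}$ has kinetic action at least $r_0^2/(2T)$, and so costs more than $\omega$ when $T$ is small. By \eqref{Young}, applied to $q=\phi+i$, it remains to show that $\omega$ minimizes length in $B_{2r_0}$ for the metric $2(Q+i)|dx|^2$, of which it is a geodesic.

Write this metric as $e^{2\psi(\log r)}|dx|^2$. A sum of log-convex functions is log-convex, so $\psi$ is convex. It is also increasing and bounded below. Extend it to a smooth convex increasing function on $\R$. Given $\delta>0$, define $\psi_\delta$ by $\psi_\delta=\psi$ on $[\log\delta,\infty)$ and $\psi_\delta'=\chi_\delta\psi'$, where $\chi_\delta$ is smooth and nondecreasing, vanishes near $-\infty$, and equals $1$ on $[\log\delta,\infty)$. Then $e^{2\psi_\delta(\log r)}|dx|^2$ is a smooth complete metric on $\R^2$ with nonpositive curvature. By the Cartan--Hadamard theorem, all its geodesics are minimizing. For small $\delta$ the path $\omega$ is one of them, and $\psi_\delta\to\psi$ uniformly as $\delta\to0$. This completes the proof.
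\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMFG}(ii) and (iii)]
Part (iii) follows from Proposition \ref{PropOneD} and Lemma \ref{LemScale}. The particular cases are given by a semiconvex $\phi$ with a corner, and by \eqref{PhiStar}.

For (ii), it suffices to treat $d=2$. Let $\varpi_f$ be the modulus of continuity of $f$ on $[\frac9{10},\frac{11}{10}]$, and choose $Q$ such that $Q(r)/\varpi_f(\sqrt{\varpi(r)})\to\infty$ as $r\to0$. Proposition \ref{PropRadial} and Lemma \ref{LemScale} give a solution with
\[\epsilon Q(|x|)=f(m(x))-f(m(0))\leq\varpi_f\big(m(x)-m(0)\big)\quad\text{near }0.\]
Hence $m(x)-m(0)\geq\sqrt{\varpi(|x|)}$ for small $|x|$.
\end{proof}

\section{The pressure of a measure-preserving map}\label{SecMap}
Here $\gamma=2$. We approximate a one-dimensional example by maps, and place rescaled copies of the approximations side by side. An \emph{incompressible flow in an interval} $I$ is a measure on $C([0,T];I)$ with finite action whose time marginals all equal Lebesgue measure on $I$. It is \emph{optimal} if it has the least action among such flows with the same plan. The distribution $\G_\eta$ is defined as before, in the interior of $I\times[0,T]$.

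Apply the proof of Proposition \ref{PropOneD} to \eqref{PhiStar}, with $M\equiv1$. For large $j$, the only minimum point of $\phi_j$ is $0$, and the trajectories have energy less than $-\min\phi_j$. So they never reach $0$, and we may take the limit as measures on paths in $[0,1]$. After a change of time, we obtain an incompressible flow $\eta_*$ in $[0,1]$, with horizon $T$, whose projection to $\T$ has price $q_*=\epsilon\phi_*$ for some $\epsilon>0$. Let $\pi_*$ be its plan.

Projection to $\T$ preserves the action. Hence $\eta_*$ is optimal, and the projection of every optimal flow $\eta$ with plan $\pi_*$ also has price $q_*$. By Lemma \ref{LemPrice}(ii), every such flow satisfies
\begin{equation}\label{GStar}
\G_\eta=-q_*'\quad\text{in }(0,1)\times(0,T).
\end{equation}

\begin{lem}\label{LemMaps}
There are invertible measure-preserving maps $h_n$ of $[0,1]$, and optimal flows $\eta_n$ with plans $(\mathrm{id},h_n)_\#dx$, such that $\G_{\eta_n}\to-q_*'$ in the sense of distributions.
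\end{lem}
\begin{proof}
We first recall a construction from \cite{B89}. Let $X$ and $Y$ be random variables, each uniformly distributed in $[0,\ell]$. Then there is a random path from $X$ to $Y$, of duration $\ell$ and speed at most $2$, which is uniformly distributed in $[0,\ell]$ at all times. To see this, attach independent random signs to $X$ and $Y$, so that they become uniform on $\R/2\ell\mathbb Z$, and let $Z$ be an independent uniform point of this circle. Move from $\pm X$ to $Z$, and then to $\pm Y$, along shortest arcs, taking time $\ell/2$ for each. The increment $Z\mp X$ is independent of $\pm X$, and likewise for $Y$, so the position is always uniform. Finally, fold the circle onto $[0,\ell]$.

Now divide $[0,1]$ into $n$ equal cells $J_1,\dots,J_n$. Split each $J_i$ into intervals $S_{ij}$, and each $J_j$ into intervals $S_{ij}'$, both of length $\pi_*(J_i\times J_j)$. Let $h_n$ translate $S_{ij}$ onto $S'_{ij}$. The plans of $h_n$ converge to $\pi_*$.

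Let $X$ be uniform in $[0,1]$. Given $X\in S_{ij}$, draw $\omega$ from $\eta_*$ conditioned on $(\omega(0),\omega(T))\in J_i\times J_j$. Then $\omega$ has law $\eta_*$. Moreover, $X$ and $\omega(0)$ lie in the same cell, and so do $h_n(X)$ and $\omega(T)$. Go from $X$ to $\omega(0)$ by the construction above, applied in each cell. Then run through $\omega$ in time $T-2/n$, and go from $\omega(T)$ to $h_n(X)$ in the same way. This is an incompressible flow for $h_n$. Thus, for $n>2/T$, an optimal flow $\eta_n$ exists, and
\[\A(\eta_n)\leq\frac{T}{T-2/n}\A(\eta_*)+\frac4n.\]
Every limit point of $\eta_n$ is incompressible, has plan $\pi_*$, and has action at most $\A(\eta_*)$. It is therefore optimal, and $\A(\eta_n)\to\A(\eta_*)$. We conclude by Lemma \ref{LemG} and \eqref{GStar}.
\end{proof}

The next lemma shows that, on the line, problems posed on disjoint intervals do not interact.

\begin{lem}\label{LemDecouple}
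Let $\eta$ be an incompressible flow in an interval, and let $I=[a,a+\ell]$ be a subinterval. Let $\eta_I$ be the restriction of $\eta$ to the paths which start in $I$, and assume that almost all of them end in $I$. Then there is an incompressible flow in $I$ with the same plan as $\eta_I$ and with action at most $\A(\eta_I)$.
\end{lem}
\begin{proof}
Replace each position by its rank,
\[Y_t(\omega)=a+\eta_I\{\sigma:\sigma(t)\leq\omega(t)\}.\]
The time marginals of $\eta_I$ have density at most $1$. Hence the law of $Y_t$ under $\eta_I$ is Lebesgue measure on $I$, and $\omega(t)=b_t(Y_t)$ almost surely, for a function $b_t$ such that $b_t-\mathrm{id}$ is nondecreasing. Also, $Y_0=\omega(0)$ and $Y_T=\omega(T)$.

Fix two times $t$ and $t'$, and consider the bilinear form
\[\mathcal E(b,\tilde b)=\int_Ib\,\tilde b\,dy-\int b(Y_t)\,\tilde b(Y_{t'})\,d\eta_I.\]
By the rearrangement inequality, it is nonnegative on pairs of nondecreasing functions. Therefore $\mathcal E(b_t,b_{t'})\geq\mathcal E(\mathrm{id},\mathrm{id})$, and
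\[\int|\omega(t)-\omega(t')|^2d\eta_I=\int_I|b_t-b_{t'}|^2dy+2\mathcal E(b_t,b_{t'})\geq2\mathcal E(\mathrm{id},\mathrm{id})=\int|Y_t-Y_{t'}|^2d\eta_I.\]
Thus $t\mapsto Y_t$ belongs to $H^1(0,T;L^2(\eta_I))$, and its energy does not exceed that of $t\mapsto\omega(t)$. It has a version with paths in $H^1$, and the law of this version is the required flow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBrenier}(ii)]
Discarding finitely many terms, we may assume that the sequences of Lemma \ref{LemMaps} are indexed by $n\geq1$. Let $\ell_n=2^{-n-2}$, $a_n=\frac14+\ell_n$ and $I_n=[a_n,a_n+\ell_n]$. These intervals tile $(\frac14,\frac12]$. Define, up to a null set,
\[\bar h(a_n+\ell_ny)=a_n+\ell_nh_n(y)\ \text{ for }y\in[0,1],\qquad\bar h=\mathrm{id}\ \text{ on }[0,\tfrac14].\]
Extend $\bar h$ to an odd map of $\T$, and set $h(x_1,x')=(\bar h(x_1),x')$.

Let $\eta$ be the flow on $\T^d$ in which $x_1$ follows the rescaled copy of $\eta_n$ in $I_n$ and its mirror image in $-I_n$, and all other motion is absent. It is incompressible, its plan is $(\mathrm{id},h)_\#dx$, and $\A(\eta)=2\sum_n\ell_n^3\A(\eta_n)$. This sum is finite, since $\A(\eta_n)$ is bounded.

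Let $\eta'$ be another incompressible flow with this plan. The map $x\mapsto|x_1|$ does not increase the action, and it sends $\eta'$ to twice an incompressible flow in $[0,\frac12]$ with the plan of $\bar h$. By Lemma \ref{LemDecouple} and the optimality of $\eta_n$, the paths of the latter flow which start in $I_n$ contribute at least $\ell_n^3\A(\eta_n)$ to its action. Hence $\A(\eta')\geq\A(\eta)$, and $\eta$ solves \eqref{B}.

By Theorem \ref{ThmKnown}, $Dp=\G_\eta$. For $x_1=a_n+\ell_ny$ with $0<y<1$, this gives
\[\partial_{x_1}p(x,t)=\ell_n\,\G_{\eta_n}(y,t),\qquad\partial_{x_1x_1}p(x,t)=\partial_y\G_{\eta_n}(y,t).\]
Suppose that $\partial_{x_1x_1}\int\chi\,p\,dt\leq C$. Then $\partial_y\int\chi\,\G_{\eta_n}dt\leq C$ in $(0,1)$ for every $n$, and Lemma \ref{LemMaps} yields $-q_*''\int\chi\,dt\leq C$. This is impossible, because $q_*''$ is unbounded below.
\end{proof}

\begin{rmk}
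The proof shows that semiconcavity fails in every neighborhood of every point of $\{x_1=\frac14\}$. The flow $\eta$ also preserves the cube $[0,\frac12]^d$. So the example is one for Brenier's problem in a cube as well, and the failure occurs in the interior.
\end{rmk}

\section{Long time behavior}\label{SecLong}
\begin{proof}[Proof of Theorem \ref{ThmLong}]
Take $F(m)=m^{1+\theta}/(1+\theta)$, and let $\bar F(m)=F(m)-F(1)-(m-1)\geq0$. After the change of variables $t=Ts$, problem \eqref{P} becomes the minimization of
\[\A(\eta)+T^2\iint_{Q_1}\bar F(m_\eta)\]
over flows on $[0,1]$ with plan $\pi$. A solution to \eqref{B} is a competitor, with cost equal to the optimal action $\A_*$. Since $\bar F$ is convex and superlinear, a minimizer $\eta^T$ exists. Denoting its density again by $m^T$, we have
\[\A(\eta^T)+T^2\iint\bar F(m^T)\leq\A_*.\]
In particular, $m^T\to1$ in $L^1(Q_1)$. Every limit point of $\eta^T$ is then incompressible with action at most $\A_*$, and so it solves \eqref{B}. It follows that
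\[\A(\eta^T)\to\A_*,\qquad T^2\iint\bar F(m^T)\to0.\]
By Lemma \ref{LemG} and Theorem \ref{ThmKnown}, $\G_{\eta^T}\to Dp$.

We now perturb $\eta^T$ by \eqref{Inner}. This replaces $\iint F(m^T)$ by $\iint F(m^T)\det(I+\epsilon D\zeta)^{-\theta}$. Differentiating at $\epsilon=0$, we find
\[\langle\G_{\eta^T},\zeta\rangle=\theta T^2\iint F(m^T)\dv\zeta=\theta T^2\iint(m^T-1)\dv\zeta+\theta T^2\iint\bar F(m^T)\dv\zeta.\]
The last term tends to $0$, and therefore
\[\theta T^2\iint(m^T-1)\dv\zeta\to-\langle p,\dv\zeta\rangle.\]
Every test function is the sum of some $\dv\zeta$ and a function of time. Since $m^T-1$ and $p$ both have zero spatial mean, the result follows.
\end{proof}

\end{document}
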